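\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dist}{\operatorname{dist}}

\title{\large Sequentially lifted inequalities and counterexamples to the real $\tau$-conjecture\\ and the $\tau$-conjecture for Newton polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider polynomials that are sums of $k$ products of $m$ factors, each factor having at most $t$ monomials. The real $\tau$-conjecture asserts that such a polynomial in one variable has $(kmt)^{O(1)}$ real roots. The $\tau$-conjecture for Newton polygons asserts the same bound for the number of edges of the Newton polygon in two variables. We disprove both conjectures, and show that even a bound of the form $\Gamma(m)(kt)^{O(1)}$ fails for every function $\Gamma$. The counterexamples come from a valid linear inequality for the epigraph of the concave function $-(a^\top x)^2$ over a multiple-choice knapsack set with small weights. We build this inequality by sequential lifting, so that it is tight at superpolynomially many values of $a^\top x$. The same inequality shows that, under the exponential time hypothesis, the knapsack problem with a mean-risk constraint has no fully polynomial-time approximation scheme.
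\end{abstract}

\section{Introduction}
\label{sect:intro}
Sparse polynomials connect real algebraic geometry, convex geometry and computational complexity. Whatever its degree, a nonzero univariate polynomial with $t$ monomials has fewer than $2t$ distinct real roots, by Descartes' rule of signs. The \emph{Newton polygon} of a bivariate polynomial is the convex hull of the exponent vectors of its monomials, so it has at most $t$ vertices. Much less is known once sparse polynomials are multiplied and then added. Consider
\begin{equation}
\label{eq:sps}
P=\sum_{r=1}^{k}\prod_{j=1}^{m}P_{rj},\qquad\text{where each $P_{rj}$ has at most $t$ monomials.}
\end{equation}
Expanding the products bounds the number of real roots, or of vertices, by $O(kt^m)$. Two conjectures, modeled on the $\tau$-conjecture of Shub and Smale \cite{SS} for integer roots, predict that the truth is polynomial.
\begin{itemize}
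\item \emph{The real $\tau$-conjecture} (Koiran \cite{Koiran}). A nonzero real univariate polynomial of the form \eqref{eq:sps} has $(kmt)^{O(1)}$ distinct real roots.
\item \emph{The $\tau$-conjecture for Newton polygons} (Koiran, Portier, Tavenas and Thomass\'e \cite{KPTT}). The Newton polygon of a bivariate polynomial of the form \eqref{eq:sps} has $(kmt)^{O(1)}$ edges.
\end{itemize}
Each conjecture implies that the permanent has no arithmetic circuits of polynomial size \cite{Koiran,KPTT,Tavenas}.

Earlier work has produced upper bounds and supporting evidence. The number of edges is $O(kt^{2m/3})$ \cite{KPTT}, and the number of real roots is $t^{O(mk^2)}$ \cite{KPT}. Briquel and B\"urgisser \cite{BB} prove that the real $\tau$-conjecture holds on average for Gaussian coefficients. Hrube\v{s} \cite{Hrubes} shows that the first conjecture implies the second. Hrube\v{s} and Yehudayoff \cite{HY} relate the second to planar projections of polytopes. Path polytopes do have projections with superpolynomially many vertices, by the constructions of Carstensen \cite{Carstensen} and Mulmuley and Shah \cite{MS}, but the associated polynomials are not known to have small representations \eqref{eq:sps}. To our knowledge, no superpolynomial lower bound has been obtained for either conjecture.

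We approach the conjectures through valid inequalities. Let the ground set $N$ be partitioned into classes $N_1,\dots,N_m$, and let
\begin{equation}
\label{eq:F}
\F=\Big\{x\in\{0,1\}^N:\ \sum_{i\in N_j}x_i=1\ \text{ for } j=1,\dots,m,\quad g^\top x=g_0\Big\}.
\end{equation}
We say that $\F$ has \emph{type} $(m,t)$ if every class has at most $t$ items and $g\in\{0,1,\dots,t\}^N$. The generating polynomial of such a set has the form \eqref{eq:sps} with $k=mt+1$. Now suppose that $\eta\ge -c^\top x$ is valid for the epigraph $\{(\eta,x)\in\mathbb{R}\times\F:\eta\ge-(a^\top x)^2\}$, that is,
\begin{equation}
\label{eq:valid}
(a^\top x)^2\le c^\top x\qquad\text{for all }x\in\F.
\end{equation}
Then the points $(a^\top x,c^\top x)$ lie on or above a parabola, and those on the parabola are vertices of their convex hull. It therefore suffices to find an inequality \eqref{eq:valid} that is tight at very many values of $a^\top x$.

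A related setting appears in the work of Yu and K\"u\c{c}\"ukyavuz \cite{YK} on epigraphs of $f(a^\top x)$, for concave $f$, under a cardinality constraint; see \cite{QLCD} for the same epigraphs under generalized upper bounds. They lift inequalities sequentially \cite{Padberg,Wolsey}, and they keep the process explicit through an induction that identifies optimal solutions of every lifting problem. We also lift sequentially, for the set \eqref{eq:F}, and carry along an exact description of the tight points. Our setting differs in that $a$ is ours to choose, so each step introduces a new digit of $a^\top x$, and any sufficiently large multiplier will do. We do not use the theorems of \cite{YK}.

Two ideas come from earlier work. Forcing many copies of a digit to agree through a hierarchy of scales is the mechanism of the parametric shortest path constructions \cite{Carstensen,MS}. To manage with a small knapsack equation, we use the fact that Kronecker powers are not rigid, discovered for Hadamard matrices by Alman and Williams \cite{AW} and extended in \cite{DL,Alman,Kivva}. We prove the special case that we need.

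\subsection{Our contributions}
For every $C$ we find a constant $m$ and, for infinitely many $t$, a set of type $(m,t)$ with a valid inequality \eqref{eq:valid} that is tight at $t^C$ values of $a^\top x$ (Theorem \ref{thm:main}). We deduce that the $\tau$-conjecture for Newton polygons and the real $\tau$-conjecture are false, even if the bound may be multiplied by an arbitrary function of $m$ (Theorems \ref{thm:newton} and \ref{thm:real}). We also show that the knapsack problem with a mean-risk constraint has no fully polynomial-time approximation scheme (FPTAS) unless the exponential time hypothesis fails (Theorem \ref{thm:fptas}).

\subsection{Outline}
Section \ref{sect:prelim} contains the notation and a lemma on matrix transposition. In Section \ref{sect:local} we construct a linear space of small codimension on which products of digits have local expressions. Section \ref{sect:lift} uses these expressions to carry out the lifting. The counterexamples appear in Section \ref{sect:tau}, and the mean-risk application in Section \ref{sect:ext}. Section \ref{sect:conclude} discusses the limits of the method.

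\section{Preliminaries}
\label{sect:prelim}
\subsection{Notation}
We write $[j]=\{1,\dots,j\}$, and $\dist$ denotes Hamming distance. A \emph{selection} is a vector $x\in\{0,1\}^N$ that picks one item from each class. A pair $(a,c)$ is \emph{valid} if \eqref{eq:valid} holds, and $x\in\F$ is \emph{tight} for the pair if $(a^\top x)^2=c^\top x$.

Any function of the item picked from one class is linear in $x$: the coefficient of $x_i$ is the value of the function at item $i$. Hence a sum of terms, each depending on a single class, is a linear function of the selection.

\subsection{Local transposition}
The next lemma shows that a small fraction of linear equations on a square matrix makes each column recoverable from few rows.

\begin{lemma}
\label{lemma:transpose}
Let $h,R$ be positive integers and $n=2^h$. Consider rational matrices with rows and columns indexed by $\{0,1\}^h$. They have a subspace $\G$ of codimension at most $3hn^2/(4R^2)$ with the following property. For all $y,p\in\{0,1\}^h$, the function $A\mapsto A(y,p)$ on $\G$ is a rational linear combination of the functions $A\mapsto A(y',p')$ with $\dist(y',p)\le R$.
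\end{lemma}
\begin{proof}
Identify the space of matrices with $(\Q^{2\times2})^{\otimes h}$. Let $\sigma_i$ transpose the $i$-th factor, so that it exchanges the $i$-th bits of the row and column indices. These involutions commute, and their product is transposition. On one factor, $(\mathrm{id}-\sigma_i)/2$ is a projection of rank one in dimension four. Thus
\[H=\sum_{i=1}^h(\mathrm{id}-\sigma_i)/2\]
is diagonalizable over $\Q$, and its eigenvalue $j$ has multiplicity $\binom hj3^{h-j}$. Transposition acts on this eigenspace as $(-1)^j$.

Let $\G$ be the sum of the eigenspaces with $|j-h/4|\le R/2$. The multiplicities divided by $n^2$ form a binomial distribution with mean $h/4$ and variance $3h/16$, so Chebyshev's inequality gives the codimension bound.

At most $R+1$ eigenvalues occur in $\G$. Hence some rational polynomial of degree at most $R$ takes the value $(-1)^j$ at each of them. Evaluating it at $H$, we find rationals $\theta_T$ such that
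\[A^\top=\sum_{T\subseteq[h],\,|T|\le R}\theta_T\Big(\prod_{i\in T}\sigma_i\Big)A\qquad\text{for all }A\in\G.\]
Read this identity at the entry $(p,y)$. The left-hand side is $A(y,p)$. The term for $T$ is a multiple of an entry of $A$ whose row index agrees with $p$ outside $T$.
\end{proof}

\begin{example}
Let $h=2$ and $R=1$. Then $\G$ is given by $(\mathrm{id}-\sigma_1)(\mathrm{id}-\sigma_2)A=0$, which amounts to one equation in sixteen unknowns. On $\G$ we have $A^\top=\sigma_1A+\sigma_2A-A$, so every column is determined by three of the four rows.
\end{example}

\section{Local Expressions for Products}
\label{sect:local}
In this section we define an ordered set of positions, a directed graph on it, and a linear space $\LL$ of assignments of polynomials to positions. These polynomials will encode the digits of $a^\top x$. We show that on $\LL$, the product of any two of them can be rewritten using only pairs joined by an arc.

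Fix an integer $B\ge3$, and set
\[s=48B^42^B,\qquad R=\frac{s}{8B},\qquad h=2^{B-1}s,\qquad n=2^h,\qquad D=\frac{n^3}{2}.\]
With these values, the space $\G$ of Lemma \ref{lemma:transpose} has codimension at most $n^2/(2B^2)$. Everything in this section depends on $B$ alone.

\subsection{Positions and arcs}
Let $I=\{0,1\}^B\times[s]$ and $Q=\{0,1\}^I$, so that $|I|=2h$ and $|Q|=n^2$. For $b\in[B]$, let
\[I_b=\{(\omega,i)\in I:\omega_b=1\}.\]
This set has $h$ elements. After ordering them, we write $y|_b\in\{0,1\}^h$ for the restriction of $y\in Q$ to $I_b$. The \emph{$b$-fiber} $F_b(y)$ consists of the points of $Q$ that agree with $y$ outside $I_b$. For each $b$ there are $n$ such fibers, each of size $n$.

The set of \emph{positions} is $V=[B]\times Q$, and $b$ is the \emph{layer} of $(b,y)$. We fix a linear order $<$ on $V$ with two properties: lower layers come first, and every set $\{b\}\times F_b(y)$ is an interval. We draw an arc $(b,y)\to(b',y')$ if $b'<b$ and at least one of the following holds:
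\begin{itemize}
\item[(A1)] $\dist(y|_{b'},y'|_{b'})\le2R$;
\item[(A2)] $y'\in F_{b'}(y)$.
\end{itemize}
A set $S\subseteq V$ is \emph{closed} if no arc leaves it. Let $S(v)$ be the set of positions reachable from $v$, including $v$. This set is closed, and the next lemma shows that it is no larger than one layer.

\begin{lemma}
\label{lemma:closure}
For every $v\in V$, $|S(v)|\le n^2$.
\end{lemma}
\begin{proof}
Consider a directed path from $v=(b,y)$ to $(b',y')$. It enters each layer at most once. Define $\omega\in\{0,1\}^B$ by setting $\omega_\ell=1$ exactly when the path enters layer $\ell$ by an arc satisfying (A1). We track the $s$ coordinates in $\{\omega\}\times[s]$ along an arc of the path that enters layer $\ell$. If the arc satisfies (A1), these coordinates lie in $I_\ell$, and at most $2R$ of them change. Otherwise they lie outside $I_\ell$, and by (A2) none of them changes. Therefore $y$ and $y'$ differ in at most $2BR=s/4$ of these coordinates.

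For a fixed $\omega$, Chebyshev's inequality shows that this holds for at most a $4/s$ fraction of all $y'\in Q$. Summing over $b'$ and $\omega$ gives $|S(v)|\le B2^B(4/s)n^2\le n^2$.
\end{proof}

\subsection{The linear space}
Let $\U$ be the space of polynomials in $\Q[Z]$ of degree less than $n/2$. Then $\U^V$ has dimension $BD$. We identify $p\in\{0,1\}^h$ with the integer in $\{0,\dots,n-1\}$ that it represents in binary. Let $\LL$ consist of all $e\in\U^V$ such that
\begin{itemize}
\item[(L1)] $\sum_{b\in[B]}e_{(b,y)}=0$ for every $y\in Q$;
\item[(L2)] for all $b,\ell\in[B]$ and every $\ell$-fiber $F$, the matrix $A$ defined by $A(y|_\ell,p)=e_{(b,y)}(p)$, for $y\in F$ and $p\in\{0,1\}^h$, belongs to $\G$.
\end{itemize}

\begin{lemma}
\label{lemma:codim}
The space $\LL$ is defined by at most $2D$ rational linear equations. In particular, $\dim\LL\ge(B-2)D$.
\end{lemma}
\begin{proof}
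Condition (L1) consists of $n^2\cdot n/2=D$ equations. Condition (L2) concerns $B^2n$ matrices and imposes at most $n^2/(2B^2)$ equations on each, for a total of at most $D$.
\end{proof}

An \emph{arc term} with \emph{head} $w'$ is a function $e\mapsto\beta(e_w,e_{w'})$, where $w\to w'$ is an arc and $\beta:\U\times\U\to\Q[Z]$ is $\Q$-bilinear. We first treat products across two layers. The proof multiplies by evaluation and interpolation, as in Toom's algorithm \cite{Toom}.

\begin{lemma}
\label{lemma:cross}
Let $b'<b$ and $y,y'\in Q$. On $\LL$, the product $e_{(b',y')}\,e_{(b,y)}$ is a sum of arc terms with heads in $\{b'\}\times F_{b'}(y')$.
\end{lemma}
\begin{proof}
The product has degree less than $n$. With $\Lambda_p$ denoting the Lagrange basis polynomials for the nodes $0,\dots,n-1$, we have
\[e_{(b',y')}\,e_{(b,y)}=\sum_p\Lambda_p(Z)\,e_{(b',y')}(p)\,e_{(b,y)}(p).\]
Fix $p$, and apply (L2) with $\ell=b'$ and Lemma \ref{lemma:transpose} to both values. The first becomes a linear combination of values of the polynomials $e_{(b',\tilde y')}$, where $\tilde y'\in F_{b'}(y')$ and $\dist(\tilde y'|_{b'},p)\le R$. The second becomes a linear combination of values of the polynomials $e_{(b,\tilde y)}$, where $\dist(\tilde y|_{b'},p)\le R$. By the triangle inequality and (A1), $(b,\tilde y)\to(b',\tilde y')$ is an arc for every such pair. Multiplying out gives the claim.
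\end{proof}

For the lifting we need all pairs of positions, and every head must precede the later of the two.

\begin{proposition}
\label{prop:local}
Let $v'<v$. On $\LL$, the product $e_{v'}e_v$ is a sum of arc terms whose heads $w'$ satisfy $w'<v$.
\end{proposition}
\begin{proof}
Write $v'=(b',y')$ and $v=(b,y)$. If $b'<b$, Lemma \ref{lemma:cross} applies, and all of layer $b'$ precedes $v$. Suppose that $b'=b$. By (L1),
\[e_{v'}e_v=-\sum_{\ell\ne b}e_{v'}e_{(\ell,y)}.\]
Each summand falls into one of three cases.

\textit{Case 1.} $\ell<b$. Lemma \ref{lemma:cross} gives arc terms with heads in layer $\ell$, and these precede $v$.

\textit{Case 2.} $\ell>b$ and $y'\in F_b(y)$. Then $(\ell,y)\to v'$ is an arc by (A2). The summand is itself an arc term, with head $v'<v$.

\textit{Case 3.} $\ell>b$ and $y'\notin F_b(y)$. Lemma \ref{lemma:cross} gives arc terms with heads in $\{b\}\times F_b(y')$. This set is an interval that contains $v'$ but not $v$, so all of it precedes $v$.
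\end{proof}

\section{Sequential Lifting of Variance Inequalities}
\label{sect:lift}
Fix closed sets $S_1,\dots,S_m$ whose union is $V$, and let $\Delta\ge2$ be an integer. In this section, constants may depend on $B$ and on these sets, but never on $\Delta$. This includes the constants in $O(\cdot)$ and $\Omega(\cdot)$.

\subsection{The knapsack set}
Let $\U_\Delta$ be the set of polynomials in $\U$ with integer coefficients in $[-\Delta,\Delta]$, and let $\LL_\Delta=\LL\cap\U_\Delta^V$. The class $N_j$ has one item for each element of $\U_\Delta^{S_j}$, so
\begin{equation}
\label{eq:classsize}
|N_j|=(2\Delta+1)^{|S_j|n/2}.
\end{equation}
A selection $x$ specifies a polynomial $u_{jv}\in\U_\Delta$ for every $j\in[m]$ and $v\in S_j$. We regard it as the copy of position $v$ held by class $j$. Let
\[J_v=\{j\in[m]:v\in S_j\},\qquad\bar u_v=\frac1{|J_v|}\sum_{j\in J_v}u_{jv}.\]
We define $\F$ as the set of selections with $\bar u\in\LL$. A selection is \emph{consistent at $v$} if $u_{jv}=\bar u_v$ for all $j\in J_v$. The points of $\F$ that are consistent at every position correspond bijectively, through $\bar u$, to the elements of $\LL_\Delta$.

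\begin{lemma}
\label{lemma:knapsack}
The set $\F$ has the form \eqref{eq:F}, with nonnegative integer weights $g_i=O(\Delta^{2D})$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:codim}, the condition $\bar u\in\LL$ can be written as $E_1=\dots=E_{2D}=0$. Here each $E_r$ is a linear form in the coefficients of the $u_{jv}$, with constant integer coefficients. Choose a constant integer $\kappa$ that bounds the $\ell_1$-norm of each form, so that $|E_r|\le\kappa\Delta$. The equations are then equivalent to
\[\sum_{r=1}^{2D}(\kappa\Delta+1)^{r-1}E_r=0,\]
because in a solution the first nonzero $E_r$ would be divisible by $\kappa\Delta+1$. The left-hand side is a sum of contributions of the classes, each of absolute value at most $(\kappa\Delta+1)^{2D}$. Add this number to the contribution of every item, and $m$ times this number to the right-hand side.
\end{proof}

Note that the knapsack equation constrains only the averages. Agreement between the copies will be enforced by the tightness of the lifted inequality.

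\subsection{Base inequalities}
Let $z=2\Delta+1$. A polynomial $u\in\U_\Delta$ is determined by the integer $u(z)$.

\begin{lemma}
\label{lemma:base}
There are a constant integer $q\ge1$ and vectors $\alpha_v,\gamma_v,\phi_{v'v}\in\Z^N$, for $v\in V$ and $v'<v$, such that every $x\in\F$ satisfies the following.
\begin{itemize}
\item[(i)] $\alpha_v^\top x=q\,\bar u_v(z)$.
\item[(ii)] $(\alpha_v^\top x)^2\le\gamma_v^\top x$, with equality if and only if $x$ is consistent at $v$.
\item[(iii)] If $x$ is consistent at every position before $v$, then $\phi_{v'v}^\top x=(\alpha_{v'}^\top x)(\alpha_v^\top x)$.
\end{itemize}
\end{lemma}
\begin{proof}
For $v'<v$, write the identity of Proposition \ref{prop:local} as $e_{v'}e_v=\sum\beta_{ww'}(e_w,e_{w'})$, where the sum is over the arcs $w\to w'$ with $w'<v$. Define
\begin{align*}
\alpha_v^\top x&=\frac q{|J_v|}\sum_{j\in J_v}u_{jv}(z),\qquad\qquad
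\gamma_v^\top x=\frac{q^2}{|J_v|}\sum_{j\in J_v}u_{jv}(z)^2,\\
\phi_{v'v}^\top x&=\sum_{w\to w',\ w'<v}\ \frac{q^2}{|J_w|}\sum_{j\in J_w}\beta_{ww'}(u_{jw},u_{jw'})(z).
\end{align*}
The copy $u_{jw'}$ in the last line exists because $S_j$ is closed. Every term depends on a single class, so all three expressions are linear in $x$. The denominators that occur do not depend on $\Delta$, and a constant $q$ clears them.

Part (i) is immediate. The difference $\gamma_v^\top x-(\alpha_v^\top x)^2$ is $q^2$ times the variance of the numbers $u_{jv}(z)$, $j\in J_v$, which gives (ii). Under the hypothesis of (iii), we have $u_{jw'}=\bar u_{w'}$ in every term. Hence
\begin{align*}
\phi_{v'v}^\top x&=q^2\sum_{w\to w',\ w'<v}\beta_{ww'}(\bar u_w,\bar u_{w'})(z)&&\text{(by linearity in the first argument)}\\
&=q^2\,\bar u_{v'}(z)\,\bar u_v(z)&&\text{(because $\bar u\in\LL$).}\qedhere
\end{align*}
\end{proof}

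We call the inequalities in (ii) the \emph{variance inequalities}. Part (iii) requires no consistency at $v$ or at any later position, and this is what allows an induction.

\subsection{The lifted inequality}
The next lemma describes one lifting step. It needs a linear expression for the cross term only at the points that are currently tight.

\begin{lemma}
\label{lemma:lift}
Let $(a,c)$ and $(\alpha,\gamma)$ be valid pairs of integer vectors. Suppose that $\phi\in\Z^N$ satisfies $\phi^\top x=(a^\top x)(\alpha^\top x)$ at every tight point of $(a,c)$. Let
\[M=1+2\big(\|\phi\|_1+(\|a\|_1+1)\|\alpha\|_1\big),\qquad a'=Ma+\alpha,\qquad c'=M^2c+2M\phi+\gamma.\]
Then $(a',c')$ is valid, and its tight points are those that are tight for both given pairs. Moreover, $a'^\top x$ determines $a^\top x$ and $\alpha^\top x$.
\end{lemma}
\begin{proof}
For $x\in\F$,
\[c'^\top x-(a'^\top x)^2=M^2\big[c^\top x-(a^\top x)^2\big]+2M\big[\phi^\top x-(a^\top x)(\alpha^\top x)\big]+\big[\gamma^\top x-(\alpha^\top x)^2\big].\]
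If $x$ is tight for $(a,c)$, only the last bracket remains. Otherwise the first bracket is at least one, the second has absolute value less than $M/2$, and the third is nonnegative. The total is then positive. The final claim holds because $a^\top x$ is an integer and $|\alpha^\top x|<M/2$.
\end{proof}

\begin{proposition}
\label{prop:lifted}
There is a valid pair $a,c\in\Z_+^N$ whose tight points are exactly the points of $\F$ that are consistent at every position. Distinct tight points have distinct values of $a^\top x$. The vectors $g,a,c$ can be computed with $O(|N|)$ arithmetic operations on integers of $O(\log\Delta)$ bits.
\end{proposition}
\begin{proof}
We start from $a=c=0$ and process the positions in increasing order. The induction hypothesis, before position $v$ is processed, has three parts.
\begin{itemize}
\item[(H1)] The pair $(a,c)$ is integral and valid, and its tight points are the points of $\F$ that are consistent at all $v'<v$.
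\item[(H2)] $a=\sum_{v'<v}\xi_{v'}\alpha_{v'}$ for some integers $\xi_{v'}$.
\item[(H3)] At a tight point, $a^\top x$ determines $(\bar u_{v'})_{v'<v}$.
\end{itemize}
These hold trivially at the start. Let $\phi=\sum_{v'<v}\xi_{v'}\phi_{v'v}$. By (H1), (H2) and Lemma \ref{lemma:base}(iii), we have $\phi^\top x=(a^\top x)(\alpha_v^\top x)$ at all tight points. We may thus apply Lemma \ref{lemma:lift} to $(a,c)$ and $(\alpha_v,\gamma_v)$. With $v$ now included, the new pair satisfies (H1) by Lemma \ref{lemma:base}(ii), and (H2) by construction. At a new tight point we have $\bar u_v\in\U_\Delta$, so $\alpha_v^\top x=q\bar u_v(z)$ determines $\bar u_v$. This gives (H3).

After the last position, it remains to make the vectors nonnegative. Let $T=3\max\{1,\|a\|_\infty,\|c\|_\infty\}$, and replace $(a_i,c_i)$ by
\[(a_i+T,\ c_i+2mTa_i+mT^2).\]
Both entries are nonnegative. A selection has $m$ items, so $a^\top x$ increases by $mT$, while $c^\top x-(a^\top x)^2$ is unchanged.

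Each entry of the vectors in Lemmas \ref{lemma:knapsack} and \ref{lemma:base} is a fixed polynomial in $\Delta$ and the coefficients describing the item. There are constantly many lifting steps, and each multiplies the bit length by at most a constant. This proves the last claim.
\end{proof}

\begin{theorem}
\label{thm:main}
For every positive integer $C$ there is an $m$ such that the following holds for infinitely many $t$. Some set $\F$ of type $(m,t)$ has a valid pair $a,c\in\Z_+^N$ with at least $t^C$ tight points, and no two tight points have the same value of $a^\top x$.
\end{theorem}
\begin{proof}
Take $B=2C+3$, and use the closed sets $S(v)$, $v\in V$, so that $m=Bn^2$. By Lemma \ref{lemma:closure} and \eqref{eq:classsize}, each class has at most $(2\Delta+1)^D$ items. By Lemma \ref{lemma:knapsack}, $\F$ has type $(m,t)$, where $t$ is a constant integer multiple of $\Delta^{2D}$.

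The pair of Proposition \ref{prop:lifted} has $|\LL_\Delta|$ tight points. By Lemma \ref{lemma:codim}, $\LL$ contains $(B-2)D$ linearly independent integer vectors that do not depend on $\Delta$. Their integer combinations belong to $\LL_\Delta$ whenever the coefficients are bounded by a small constant times $\Delta$. Therefore $|\LL_\Delta|=\Omega(\Delta^{(2C+1)D})$. For large $\Delta$ this exceeds $t^C=O(\Delta^{2CD})$.
\end{proof}

\section{Counterexamples to the Two Conjectures}
\label{sect:tau}
We pass from knapsack sets to sums of products by interpolation. This is the device of Ben-Or's formula for the elementary symmetric polynomials; see \cite{NW}.

\begin{lemma}
\label{lemma:interpolate}
Let $\F$ have type $(m,t)$, and let $\mathsf m_i$, $i\in N$, be monomials with rational coefficients. Then $\sum_{x\in\F}\prod_{i:x_i=1}\mathsf m_i$ has the form \eqref{eq:sps} over $\Q$, with $k=mt+1$.
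\end{lemma}
\begin{proof}
The sum is the coefficient of $W^{g_0}$ in $\prod_{j=1}^m\sum_{i\in N_j}W^{g_i}\mathsf m_i$, which has degree at most $mt$ in $W$. By Lagrange interpolation, there are rationals $\lambda_r$ such that this coefficient equals
\[\sum_{r=1}^{mt+1}\lambda_r\prod_{j=1}^m\Big(\sum_{i\in N_j}r^{g_i}\mathsf m_i\Big).\]
Each factor has at most $t$ monomials, and $\lambda_r$ can be absorbed into the first.
\end{proof}

\begin{theorem}
\label{thm:newton}
For every positive integer $C$ there is an $m$ such that, for infinitely many $t$, some $P\in\Q[X,Y]$ of the form \eqref{eq:sps} with $k=mt+1$ has a Newton polygon with at least $t^C$ edges.
\end{theorem}
\begin{proof}
Take $\F,a,c$ from Theorem \ref{thm:main}, and let
\[P(X,Y)=\sum_{x\in\F}X^{a^\top x}Y^{c^\top x}.\]
Lemma \ref{lemma:interpolate} applies with $\mathsf m_i=X^{a_i}Y^{c_i}$. No terms of this sum cancel, so the Newton polygon is the convex hull of the points $(a^\top x,c^\top x)$, $x\in\F$. Let $x^*$ be tight, and let $\rho=a^\top x^*$. For $x\in\F$,
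\begin{equation}
\label{eq:tangent}
2\rho\,a^\top x-c^\top x=\rho^2-(a^\top x-\rho)^2-\big[c^\top x-(a^\top x)^2\big].
\end{equation}
This equals $\rho^2$ at $x=x^*$, and it is at most $\rho^2-1$ at every other point of $\F$. Hence $(\rho,\rho^2)$ is a vertex. There are at least $t^C$ such vertices, and thus at least $t^C$ edges.
\end{proof}

By \cite{Hrubes}, a counterexample for Newton polygons also refutes the real $\tau$-conjecture. Here a direct argument is short.

\begin{theorem}
\label{thm:real}
For every positive integer $C$ there is an $m$ such that, for infinitely many $t$, some nonzero $P\in\Q[X]$ of the form \eqref{eq:sps} with $k=mt+1$ has at least $(t^C-1)/2$ distinct positive roots.
\end{theorem}
\begin{proof}
Take $\F,a,c$ from Theorem \ref{thm:main}. List the tight points as $x^1,\dots,x^L$, in increasing order of $\rho_l=a^\top x^l$. For signs $\epsilon\in\{-1,1\}^N$, let $\epsilon(x)=\prod_{i:x_i=1}\epsilon_i$. If the signs are independent and uniform, then $\epsilon(x^l)\ne\epsilon(x^{l+1})$ with probability $1/2$, because $x^l\ne x^{l+1}$. We can therefore fix signs for which this happens for at least $(L-1)/2$ indices $l$.

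Let $K=|\F|+1$, and define
\[P(X)=\sum_{x\in\F}\epsilon(x)\,K^{-c^\top x}X^{a^\top x}.\]
Lemma \ref{lemma:interpolate} applies with $\mathsf m_i=\epsilon_iK^{-c_i}X^{a_i}$. Evaluate $P$ at $X=K^{2\rho_l}$. By \eqref{eq:tangent}, the term of $x^l$ has absolute value $K^{\rho_l^2}$, and each of the other terms has absolute value at most $K^{\rho_l^2-1}$. There are fewer than $K$ other terms, so $P(K^{2\rho_l})$ is nonzero and has sign $\epsilon(x^l)$. Each sign change yields a root in the open interval $(K^{2\rho_l},K^{2\rho_{l+1}})$, and these intervals are disjoint.
\end{proof}

In both theorems, $m$ stays fixed as $t$ grows, and $kt\le(m+1)t^2$. Given any exponent $d$ and any function $\Gamma$, a choice of $C>2d$ therefore violates the bound $\Gamma(m)(kt)^d$ for large $t$. In particular, both conjectures are false.

\begin{remark}
Theorem \ref{thm:newton} holds over every infinite field. The interpolation needs only $mt+1$ distinct nonzero elements, and each vertex that we exhibit has coefficient exactly one.
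\end{remark}

\section{Extensions}
\label{sect:ext}
The lifted inequality also has a consequence for mean-risk functions, the application considered in \cite{YK}. Given profits $\pi$, means $\mu$ and variances $\nu$ in $\Z_+^N$, and an integer capacity $\mu_0$, consider
\begin{equation}
\label{eq:cckp}
\max\Big\{\pi^\top x:\ \mu^\top x+\sqrt{\nu^\top x}\le\mu_0,\ x\in\{0,1\}^N\Big\}.
\end{equation}
This is the chance-constrained knapsack problem with independent normal sizes and a safety margin of one standard deviation. Goyal and Ravi \cite{GR} give a polynomial-time approximation scheme, and Shabtai, Raz and Shavitt \cite{SRS} give an FPTAS that relaxes the constraint; see also \cite{De,KL}. To our knowledge, the existence of an FPTAS that respects the constraint has not been decided.

The exponential time hypothesis \cite{IP} states that, for some $\varepsilon_0>0$, no deterministic algorithm decides 3-SAT on $r$ variables in time $O(2^{\varepsilon_0r})$.

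\begin{theorem}
\label{thm:fptas}
Under the exponential time hypothesis, problem \eqref{eq:cckp} has no FPTAS.
\end{theorem}
\begin{proof}
Fix $B\ge3$, and let a 3-CNF formula on $r$ variables be given. We use the closed sets $S(v_1)\cup S(v_2)\cup S(v_3)$ for all $v_1,v_2,v_3\in V$. Constants below may depend on $B$.

\textit{Encoding the assignments.} Let $d=(B-2)D$ and $l=\lceil r/d\rceil$. We view the coefficients of the polynomials $e_v$ as the coordinates of $\U^V$. By Lemma \ref{lemma:codim}, $\LL$ projects onto some $d$ of these coordinates. Hence there are a constant integer $\kappa\ge1$ and integer vectors $e^1,\dots,e^d\in\LL$ whose projections are $\kappa$ times the unit vectors. Set $\Delta=2^l\sum_i\|e^i\|_\infty$.

From a chosen coordinate with integer value $\zeta$, we read the $l$ bits of $\lfloor\zeta/\kappa\rfloor\bmod2^l$. We identify $r$ of these $dl$ bits with the Boolean variables. Each variable is then a function of one polynomial $e_v$. Every assignment arises from an element of $\LL_\Delta$, namely from some $\sum_i\zeta_ie^i$ with integers $0\le\zeta_i<2^l$.

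Take $\F,a,c$ from Proposition \ref{prop:lifted}. Assign each clause to a class $j$ such that $S_j$ contains the positions of its variables. For $i\in N_j$, increase $c_i$ by one if the copies in item $i$ falsify some clause assigned to $j$. After this change,
\begin{equation}
\label{eq:sat}
\text{the formula is satisfiable}\iff c^\top x\le(a^\top x)^2\text{ for some }x\in\F.
\end{equation}

\textit{Encoding the set $\F$.} Let $G=1+m\|g\|_\infty$. Since $\F\ne\emptyset$, we have $0\le g_0<G$. Define
\[\pi_i=g_i+G\big((m+1)^{j-1}+(m+1)^m\big)\ \text{ for }i\in N_j,\qquad\pi_0=g_0+G\Big(\sum_{j=1}^m(m+1)^{j-1}+m(m+1)^m\Big).\]
Every $x\in\F$ has $\pi^\top x=\pi_0$. Conversely, let $x\in\{0,1\}^N$ satisfy $\pi^\top x=\pi_0$. As $\pi_0<G(m+1)^{m+1}$, it has at most $m$ items. Reducing modulo $G$ gives $g^\top x=g_0$. Comparing digits in base $m+1$ then shows that $x$ picks one item from each class. Thus $\F=\{x\in\{0,1\}^N:\pi^\top x=\pi_0\}$.

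Now let $K=1+\|a\|_1$, and set
\[\mu=K\pi-a\ge0,\qquad\nu=c,\qquad\mu_0=K\pi_0.\]
A point with $\pi^\top x>\pi_0$ has $\mu^\top x>\mu_0$, so it is infeasible in \eqref{eq:cckp}. A point with $\pi^\top x=\pi_0$ is feasible exactly when $\sqrt{c^\top x}\le a^\top x$. By \eqref{eq:sat}, the optimal value is $\pi_0$ if the formula is satisfiable, and at most $\pi_0-1$ otherwise. An FPTAS with accuracy $\varepsilon=1/(2\pi_0)$ distinguishes the two cases.

\textit{Running time.} We have $|N|=O(\Delta^{3D})$, $\pi_0=O(\Delta^{2D})$ and $\Delta^D=O(2^{r/(B-2)})$, and all numbers have $O(r)$ bits. Suppose that the running time of the FPTAS is at most a constant times the $d_0$-th power of the product of the input length and $1/\varepsilon$, where $d_0\ge1$. Then we decide the formula in time $2^{5d_0r/(B-2)}r^{O(1)}$. The exponent $d_0$ does not depend on $B$, so a large enough $B$ contradicts the hypothesis.
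\end{proof}

\section{Concluding Remarks}
\label{sect:conclude}
We have lifted a sequence of variance inequalities into one valid inequality for a concave quadratic over a knapsack set with small weights. Its tight points refute the real $\tau$-conjecture and the $\tau$-conjecture for Newton polygons, and they rule out an FPTAS for \eqref{eq:cckp} under the exponential time hypothesis. We close with the limits of the construction.

The exponent grows slowly with the number of factors. In Theorem \ref{thm:main} we have $\log m=O(B^44^B)$, so $C=\Omega(\log\log m)$. Knapsack sets cannot give an exponent beyond $O(\log m)$. Indeed, split the classes into two halves and condition on the weight of the first half. A planar projection of $\mathrm{conv}(\F)$ is then the convex hull of at most $mt+1$ Minkowski sums of two smaller polygons of the same kind. This recursion, which is Gusfield's argument for paths \cite{Gusfield}, bounds the number of vertices by $(mt)^{O(\log m)}$. The correct order of the exponent remains open.

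Our results do not close this route to lower bounds for the permanent. It is shown in \cite{KPTT} that a bound of $2^{(m+\log kt)^{\delta}}$ on the number of edges, for some fixed $\delta<2$, would already suffice. Our examples do not contradict such a bound for any $\delta>1$. They also say nothing about the conjecture of Shub and Smale, since the roots in Theorem \ref{thm:real} need not be integers.

\end{document}
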